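\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ve}{\mathbf e}
\newcommand{\vv}{\mathbf v}
\newcommand{\vs}{\mathbf s}

\title{A Universal Piecewise Linear Homeomorphism of the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a single piecewise linear homeomorphism $f$ of the circle, with rational coefficients, for which it is undecidable whether the iterates of a given rational point ever reach $0$. The input to the computation is stored entirely in the starting point. Thus one rational number, updated by a fixed rule that is reversible, continuous, and order-preserving, suffices for universal computation. The map is topologically conjugate to an irrational rotation. It can be chosen arbitrarily close to any given rotation, with all of its slopes arbitrarily close to $1$. The construction also gives a fixed piecewise constant vector field on the torus with undecidable point-to-point reachability.
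\end{abstract}

\section{Introduction}

How much can be computed by applying a piecewise linear bijection, over and over, to one number? For bijections of a finite range of integers, Eppstein~\cite{Epp} gave two contrasting answers. Finding the $n$th iterate is complete for $\mathsf{FP}^{\mathsf{PSPACE}}$ in general. When every slope is $1$, an argument that he credits to Mark Bell solves the problem in polynomial time. In the hardness proof, the bijection is part of the input and grows with the memory to be simulated. It reaches the bits of its argument by shuffling them.

To give a \emph{fixed} map unbounded memory, we can let it act on rational numbers. This leads to the \emph{reachability problem} for one-dimensional piecewise affine maps: given a piecewise linear function $f$ with rational coefficients, and rational numbers $x$ and $y$, is $f^{(n)}(x)=y$ for some $n$? Koiran, Cosnard, and Garzon raised the question of its decidability in 1994, after proving the two-dimensional problem undecidable~\cite{KCG}. Their question allows $f$ to be discontinuous and many-to-one, and makes it part of the input.

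We consider a much more restricted case, in which $f$ is fixed in advance and is an orientation-preserving homeomorphism of the circle $\mathbb R/\mathbb Z$. Such a map cannot shuffle anything, because it preserves the cyclic order of points. If it has no periodic point, Denjoy's theorem says that a continuous change of coordinates turns it into a rotation. It then has zero entropy, nearby points stay nearby forever, and all orbits have the same combinatorial structure. Nevertheless, a map of this kind can be a universal computer.

\subsection{New results}

Call a circle homeomorphism \emph{rational piecewise linear} if it preserves orientation and has finitely many linear pieces, with rational endpoints and coefficients. Call it \emph{universal} if, from any Turing machine, one can compute in polynomial time a rational point $x$ with the following property. If the machine halts on the empty input, then $f^{(n)}(x)=0$ for some $n\ge0$. Otherwise, $f^{(n)}(x)\ne0$ for all integers $n$.

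\begin{itemize}
\item There is a universal rational piecewise linear homeomorphism of the circle, topologically conjugate to an irrational rotation (Theorem~\ref{thm:main}). In particular, reachability is undecidable for a fixed piecewise affine bijection of $[0,1)$ and a fixed target.
\item There is a fixed rectangular grid on the torus, with a constant rational vector field in each cell, for which it is undecidable whether the trajectory from a given rational point passes through a fixed grid vertex (Theorem~\ref{thm:flow}).
\item Universal maps can be found arbitrarily close to every rotation, with every slope in $(1-\varepsilon,1+\varepsilon)$ (Theorem~\ref{thm:near}). In contrast, when all slopes equal $1$, every rational orbit is finite.
\end{itemize}

The proof follows $f$ through a form of Euclid's algorithm, which replaces it by return maps at smaller and smaller scales. We design $f$ so that the algorithm alternates between one fixed sequence of steps and repetitive stretches of increasing length. The digits of the starting point form a queue. Each repetitive stretch copies this queue to a smaller scale, and the fixed sequence removes one symbol and appends two.

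\subsection{Related work}

The positive results on one-dimensional reachability that are closest to our setting concern maps with two pieces. Ghahremani, Kelmendi, and Ouaknine~\cite{GKO} proved decidability when such a map is injective. Bournez, Kurganskyy, and Potapov~\cite{BKP} proved it when each piece maps onto the whole interval. These papers describe the general problem as open, and we know of no published solution. Undecidability is known in one dimension when the pieces may be nonlinear rational functions~\cite{KPS}.

In two dimensions, a tape can be stored in the digits of two coordinates and shifted by stretching one and shrinking the other~\cite{Moo,KCG}. Recent planar examples of universality include billiards with curved walls~\cite{MR} and systems of lenses and mirrors~\cite{AJMS}. For piecewise constant vector fields, reachability is decidable in the plane and undecidable in three dimensions~\cite{AMP}. Asarin and Schneider~\cite{AS} related the intermediate case of surfaces to the one-dimensional piecewise affine problem.

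Rational piecewise linear circle homeomorphisms without periodic points were studied by Boshernitzan~\cite{Bos}. Belk, Hyde, and Moore~\cite{BHM} found one that is periodic under renormalization. Their example is the closest precursor of our repetitive stretches. Our trimming operation is a relative of Rauzy induction~\cite{Rau}. Run backwards, it is a weighted version of the twisting in Penner's construction of pseudo-Anosov maps~\cite{Pen}. Describing a point by one digit per step of Euclid's algorithm is the idea of Ostrowski numeration, and computing with a queue goes back to Post (see~\cite{Min}).

\section{Flows on toroidal grids}

\begin{definition}
A \emph{grid} is a rectangular torus divided into rows and columns. Each row $i$ has a positive rational height $h_i$, each column $j$ has a positive rational width $w_j$, and each cell has a positive rational \emph{steepness} $\sigma_{ij}$. We refer to both heights and widths as \emph{sizes}. A \emph{trajectory} is a continuous curve that runs rightwards and downwards, with slope $-\sigma_{ij}$ in cell $(i,j)$.
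\end{definition}

\begin{observation}\label{obs:return}
Each point lies on a unique trajectory. The first-return map of the trajectories to a vertical grid line, scaled to have length one, is a rational piecewise linear homeomorphism.
\end{observation}

\begin{proof}
Within column $j$, divide vertical distances in each row $i$ by $\sigma_{ij}$. In these coordinates all trajectories have slope $-1$, and crossing the column rotates the vertical circle by $w_j$. The return map is a composition of these rotations and changes of coordinates.
\end{proof}

\subsection{Trimming}

A trajectory that stays in row $i$ for one horizontal turn around the torus descends by $\sum_j\sigma_{ij}w_j$. We call this number the \emph{pitch} of the row. Symmetrically, the pitch of column $j$ is $\sum_i h_i/\sigma_{ij}$.

If the size of a row exceeds its pitch, we may \emph{trim} it: we delete from its top a strip whose height is the pitch, and glue together the two boundaries of the strip. We trim a column in the same way, deleting a vertical strip from its interior.

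\begin{observation}\label{obs:trim}
Two points outside the deleted strip lie on one trajectory before trimming if and only if they do so afterwards. Their order along the trajectory is preserved.
\end{observation}

\begin{proof}
Every trajectory that enters the strip makes exactly one turn in it. It therefore leaves at the point that is glued to its point of entry.
\end{proof}

\subsection{Classes of rows and columns}

Our grid will have three classes of rows, $A,C,E$, and three classes of columns, $B,D,F$. Every class will have the same number $k$ of members, and the members of a class will have equal sizes. For a row class $X$ and a column class $Y$, we choose a list of $k$ steepnesses. We use its $k$ cyclic shifts for the $k\times k$ cells where the two classes meet. Let $\Omega_{XY}$ be the sum of the list, and let $\Omega_{YX}$ be the sum of its reciprocals.

If $\vs=(s_A,s_B,s_C,s_D,s_E,s_F)$ is the vector of sizes, then trimming every member of a class $X$, of either kind, performs the linear operation
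\begin{equation}\label{eq:trim}
s_X\leftarrow s_X-\sum_Y\Omega_{XY}s_Y,
\end{equation}
where $Y$ ranges over the three classes of the other kind. We will apply this operation, and use the word pitch for the sum in it, even for vectors that have negative coordinates.

The next lemma lets us choose $\Omega_{XY}$ and $\Omega_{YX}$ independently, provided that their product is large.

\begin{lemma}\label{lem:sums}
For each constant $\beta$, the following holds for all sufficiently large $k$. Let $P$ and $Q$ be positive rationals with numerators and denominators at most $k^\beta$, and with $PQ\ge2k^2$. Then there is a list of $k$ positive rationals whose sum is $P$ and whose reciprocals sum to $Q$.
\end{lemma}

\begin{proof}
Define the cost of a list to be the sum of its entries and their reciprocals. The length of a list is at most its cost. We first show that, for each fraction $r/n$ with $n\le k^{O(1)}$, there is a list of cost $O(\sqrt k)$ whose sum is $r/n$ modulo $1$ and whose reciprocals sum to an integer.

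Let $H=\lceil k^{1/4}\rceil$. If $n\le H$, use fewer than $n$ copies of $1/n$. Otherwise, assume that $n\le r<2n$, let $n_1=\lfloor n/H\rfloor$, and write $r=in_1+n_2$ with $n_1\le n_2<2n_1$. Then $0\le i\le4H$. Take $i$ copies of $n_1/n$ and one copy of $n_2/n$, at cost $O(H^2)$. Their sum is $r/n$, and their reciprocals sum to $in/n_1+n/n_2$. Recursively find lists for $-in/n_1$ and $-n/n_2$, invert their entries, and append them. The denominators shrink by a factor of at least $H/2$ at each level. The recursion therefore has bounded depth, and total cost $O(H^2)$.

Now consider $P$ and $Q$. By scaling all entries by a common factor, and increasing $\beta$, we may assume that $Q=\lfloor1.1k\rfloor$ and $P>1.8k$. Begin with the single entry $P-Q$. Append the inverted entries of a list for $-1/(P-Q)$. It remains to find $k'=k-o(k)$ entries with prescribed \emph{integer} sum $P'=1.1k-o(k)$ and integer reciprocal sum $Q'=1.1k-o(k)$.

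Define the excess of a list to be the pair consisting of its sum minus its length and its reciprocal sum minus its length. The lists
\[
(3,3,3),\qquad(2,2),\qquad(\tfrac12,\tfrac12),\qquad(1)
\]
have excesses $(6,-2)$, $(2,-1)$, $(-1,2)$, and $(0,0)$. We need excess $(P'-k',Q'-k')$. After using at most two copies of the first list, the remaining excess $(x,y)$ satisfies $x\equiv y\pmod3$, and both coordinates are $0.1k+o(k)$. Use $(2x+y)/3$ copies of the second list and $(x+2y)/3$ copies of the third. This takes $0.4k+o(k)$ entries. Fill the remaining places with ones.
\end{proof}

\section{A grid that can be trimmed forever}\label{sec:forever}

Fix an integer $\ell\ge3$, to be specified later. For a large integer $M$, let
\[
g=M-1/M,\qquad z=M^{-2},\qquad L=M^{2\ell}.
\]
From now on, asymptotic notation refers to $M\to\infty$. In this section we choose the eighteen coefficients $\Omega_{XY}$, each as a rational function of $M$. The formulas come from solving the equations in the proof of Lemma~\ref{lem:word}.

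Let
\begin{gather*}
\delta_0=L^7-L^6,\qquad\delta_1=1-L^{-2},\qquad\Delta=\delta_0-\delta_1,\\
\eta=gM\delta_0-\Delta,\qquad\eta'=M\Delta-g\delta_1,
\end{gather*}
so that $\Delta\sim L^7$, $\eta\sim M^2L^7$, and $\eta'\sim ML^7$. The coefficients among the first four classes are
\begin{align*}
\Omega_{AB}&=g,&\Omega_{BA}&=g,\\
\Omega_{AD}&=1,&\Omega_{DA}&=L^2,\\
\Omega_{BC}&=1,&\Omega_{CB}&=(2\eta+\eta')/\Delta\sim2M^2,\\
\Omega_{CD}&=1,&\Omega_{DC}&=(2\eta'+L^2M\Delta)/\eta\sim L^2/M.
\end{align*}
Next define, in order,
\begin{gather*}
d_2=L^2M,\qquad a=M+g+d_2,\qquad c_2=\Omega_{CB}+d_2,\qquad d_1=L^2a+\Omega_{DC}c_2,\\
b=1+ga+c_2,\qquad d=d_1+d_2,\qquad c_1=\Omega_{CB}b+d,\qquad c=c_1+c_2.
\end{gather*}
Here $a\sim c_2\sim L^2M$, $b\sim L^2M^2$, and $c\sim c_1\sim d\sim d_1\sim L^4M$. The remaining coefficients are
\begin{align*}
\Omega_{FA}&=1/(2a),&\Omega_{AF}&=g(L^7-b)-d\sim ML^7,\\
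\Omega_{EB}&=L^{-6},&\Omega_{BE}&=g(ML^7-a)-c\sim M^2L^7,\\
\Omega_{FC}&=1/(2c),&\Omega_{CF}&=\eta+L^6\Omega_{CB}-c_1\sim M^2L^7,\\
\Omega_{ED}&=1/(2d),&\Omega_{DE}&=\Omega_{DC}(\eta-c)+L^2(ML^6-a)-\eta'\sim ML^9,\\
\Omega_{EF}&=1/2-b/L^6,&\Omega_{FE}&=ML^6/(2a)-1\sim L^4/2.
\end{align*}
Multiplying the two entries in each of these nine lines gives the following.

\begin{observation}\label{obs:products}
For large $M$, all the coefficients are positive, and $\Omega_{XY}\Omega_{YX}\ge M^2/2$ for every row class $X$ and column class $Y$.
\end{observation}

Define two vectors of sizes,
\[
\ve=(M,1,0,0,0,0),\qquad\vv=(a,b,c,d,1,1)-L^7\ve.
\]
By the choices of $\Omega_{AF}$ and $\Omega_{BE}$, the pitches of $A$ and $B$ at $\vv$ are zero. A \emph{short step} trims $A$ and then $B$. It fixes $\vv$. It takes $\ve$ to $z\ve$, because $M-g=Mz$ and $1-g/M=z$. A \emph{long step} trims the classes
\[
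E,\ F,\ C,\ B,\ D,\ C,\ A,\ D
\]
in that order.

\begin{lemma}\label{lem:word}
A long step takes $L^7\ve+\vv$ to $\ve$, and takes $\delta_0\ve+\vv$ to $\delta_1\ve+\vv$.
\end{lemma}

\begin{proof}
The first vector is $(a,b,c,d,1,1)$, and the second is the first minus $L^6\ve$. The table lists the amounts subtracted by the eight successive operations~\eqref{eq:trim}.
\[
\begin{array}{c|l|l}
&\text{from }L^7\ve+\vv&\text{from }\delta_0\ve+\vv\\\hline
E&\Omega_{EB}b+\Omega_{ED}d+\Omega_{EF}=1&1-L^6\Omega_{EB}=0\\
F&\Omega_{FA}a+\Omega_{FC}c=1&1-ML^6\Omega_{FA}+\Omega_{FE}=0\\
C&\Omega_{CB}b+d=c_1&c_1-L^6\Omega_{CB}+\Omega_{CF}=\eta\\
B&ga+c_2=b-1&gM\delta_0-\eta=\Delta\\
D&L^2a+\Omega_{DC}c_2=d_1&L^2(a-ML^6)+\Omega_{DC}(c-\eta)+\Omega_{DE}=-\eta'\\
C&\Omega_{CB}+d_2=c_2&\eta-\Omega_{CB}\Delta+\eta'=-\eta\\
A&g+d_2=a-M&g\delta_0-g\Delta+\eta'=M\Delta\\
D&L^2M=d_2&-\eta'+\Omega_{DC}\eta-L^2M\Delta=\eta'
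\end{array}
\]
In the last column, the pitches of $A$ and $B$ are obtained by updating their initial values $g\delta_0$ and $gM\delta_0$. The second pitches of $C$ and $D$ are obtained by updating their first pitches. The subtractions in the middle column leave $(M,1,0,0,0,0)$, and those in the last column total $\Delta\ve$.
\end{proof}

For $N\ge10$, let
\[
t_N=L^{-N(N-1)/2},\qquad\vs_N=(t_N-L^{-2}t_{N+1})\,\ve+t_{N+1}\vv.
\]
Thus $t_{N+1}=L^{-N}t_N$. \emph{Stage $N$} consists of $(N-7)\ell$ short steps followed by one long step.

\begin{lemma}\label{lem:stage}
Stage $N$ takes $\vs_N$ to $\vs_{N+1}$, and all sizes remain positive throughout it.
\end{lemma}

\begin{proof}
Write $t=t_{N+1}$ and $t'=t_{N+2}$. The short steps multiply the coefficient of $\ve$ by $L^{7-N}$, producing
\begin{equation}\label{eq:mix}
(L^7t-L^6t')\ve+t\vv=(t-t')(L^7\ve+\vv)+t'(\delta_0\ve+\vv).
\end{equation}
By Lemma~\ref{lem:word}, the long step then produces $(t-t')\ve+t'(\delta_1\ve+\vv)=\vs_{N+1}$. This vector is positive, since $t>(L^7+L^{-2})t'$. Undoing an operation~\eqref{eq:trim} preserves positivity, so all the earlier vectors of the stage are positive too.
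\end{proof}

Consequently, any grid that has these coefficients and has sizes $\vs_{10}$ can be trimmed through all the stages.

\section{Storing a queue in a point}

\subsection{The queue machine}

We simulate a deterministic machine with states $1,\dots,r$ and a queue of symbols from $\{0,1,\dots,m\}$. In each step it removes the front symbol and, depending on that symbol and its state, changes state and appends exactly two symbols. We call $0$ the \emph{blank} and $1$ the \emph{marker}, and we require the following.
\begin{itemize}
\item On reading a blank, the machine keeps its state and appends two blanks.
\item The machine halts when it reads the marker in state $r$. In the runs that we consider, this happens only when the rest of the queue is blank.
\item In these runs, the queue always contains exactly one marker. Initially it has length at least four and has a blank at its front.
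\end{itemize}

There is a fixed machine of this kind to which the halting problem reduces in polynomial time. Take the standard simulation of a universal Turing machine by a queue, in which the tape circulates with a marker between its ends and each step appends at most two symbols. When the simulated machine halts, erase everything but the marker, and then enter state $r$. Finally, introduce $0$ as a new symbol that is ignored when read, and use it to pad each appended word to length two. Fix this machine, and set $\ell=m+2$.

The queue grows by one symbol per step. We will simulate in stage $N$ the step at which it has length $N-6$. Index its symbols as $\alpha_0,\dots,\alpha_{N-7}$, from back to front. Give the symbols the values
\[
[0]=0,\qquad[\alpha]=gz^{\alpha}\quad(1\le\alpha\le m).
\]
Choose one row of class $A$ as the \emph{working row}, and one vertical grid line as the \emph{base line}. We represent the configuration in state $q$ by a point, the \emph{token}, on the base line at height
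\begin{equation}\label{eq:code}
y=t_N\sum_{i=0}^{N-7}[\alpha_i]L^{-i}+t_{N+1}\,qL^6
\end{equation}
above the bottom of the working row.

\subsection{The transition table}

For each pair $(q,\alpha)$ of a state and a symbol, define its \emph{input value} to be $qL^6+L^7[\alpha]$. Number the pairs so that their input values are $I_1<\dots<I_J$. For large $M$, these values are at least $L^6$, differ by at least $L^6$, and are $O(L^7/M)$. The last pair is the halting pair $(r,1)$.

Suppose that pair $j<J$ leads to state $q'$, and appends $\beta$ and then $\gamma$. Set
\[
U_j=[\beta]L^{-1}+[\gamma],\qquad\kappa_j=(I_j-U_j-q'L^6)/\eta'.
\]
For the halting pair, set $U_J=\kappa_J=0$. If pair $j$ reads a blank, then $U_j=\kappa_j=0$ as well. In every other case, $L^7[\alpha]\ge L^7[m]\sim M^5L^6$, and so
\[
L^6/\eta'\le\kappa_j=O(M^{-2}).
\]
With $P_0=\kappa_0=0$, define
\[
P_j=I_j-U_j-\kappa_jd_2,\qquad p_j=P_j-P_{j-1}-\kappa_{j-1}d.
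\]
Each $p_j$ is within $o(L^6)$ of $I_j-I_{j-1}$, where $I_0=0$. Hence $L^6/2\le p_j\le L^7$.

We can now specify the grid. Let $k=\lfloor M/2\rfloor$. Going right from the base line, place for each $j=1,\dots,J$ in turn:
\begin{itemize}
\item a column of class $F$, with steepness $p_j$ in the working row, whose right boundary we call \emph{station $j$};
\item then, if $\kappa_j\ne0$, a column of class $D$, with steepness $\kappa_j$ in the working row.
\end{itemize}
The other columns follow in any order.

We have prescribed a bounded number of entries in two of the nine steepness lists. They satisfy
\[
\sum p_j=o(\Omega_{AF}),\quad\sum\frac1{p_j}=o(\Omega_{FA}),\quad
\sum\kappa_j=o(\Omega_{AD}),\quad\sum_{\kappa_j\ne0}\frac1{\kappa_j}=O(LM)=o(\Omega_{DA}).
\]
For each of these two lists, the sum and reciprocal sum that remain to be supplied have product at least $L^2/2$. Observation~\ref{obs:products} covers the other seven lists. All the required sums are fixed rational functions of $M$, so their numerators and denominators are $M^{O(1)}$. For large $M$, Lemma~\ref{lem:sums} therefore completes all nine lists so as to realize the coefficients of Section~\ref{sec:forever}.

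Fix $M$ large enough for this and for the estimates in the next proof, all of which are uniform in $N$. Give the grid the sizes $\vs_{10}$, and call it $G$. Its \emph{target} is the vertex where station $J$ meets the bottom of the working row. Neither $G$ nor its target depends on the input to the queue machine.

\subsection{Simulating one step}

Between trimming operations we will \emph{slide} the token along its trajectory, inside the working row. Sliding rightwards across a column lowers it by the width of the column times its steepness. We must keep the token below every strip that is deleted from the working row.

\begin{lemma}\label{lem:step}
Suppose that, at the start of stage $N$, the token represents a configuration in a run of the queue machine. If the configuration is halting, the token can be slid to the target during the stage. Otherwise it can be slid, staying strictly inside the working row, so that it represents the next configuration at the start of stage $N+1$. In neither case is it deleted.
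\end{lemma}

\begin{proof}
Let $j$ be the number of the pair $(q,\alpha_{N-7})$, and drop the subscript from $I_j,U_j,P_j,\kappa_j$. Write $t=t_{N+1}$, $t'=t_{N+2}$, $n=(N-7)\ell$, and
\[
\tau=\sum_{i=0}^{N-8}[\alpha_i]L^{-i-2}.
\]
Both $U$ and $\tau$ are $O(1/M)$, and $t'\le L^{-11}t$. The token moves in four phases.

\smallskip\noindent\emph{Copying the queue.}
Number the short steps from $0$ to $n-1$. Call step $h$ \emph{active} if $h=i\ell+\alpha_i$ for some nonblank $\alpha_i$ with $i\le N-8$. Step $n-1$ is not active, because $m<\ell-1$. By~\eqref{eq:code}, the height of the token is
\[
y=\sum_{h\text{ active}}gz^ht_N+tI.
\]
Just before step $h$, the pitch of the working row is $gz^h(t_N-L^{-2}t)$. If the step is active, we first slide the token rightwards through one full turn. This replaces the term $gz^ht_N$ of its height by $gz^hL^{-2}t=t[\alpha_i]L^{-i-2}$.

For $-1\le h\le n-2$, where $h=-1$ denotes the start of the stage, the height of the row after step $h$ is
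\[
Mz^{h+1}(t_N-L^{-2}t)+t(a-ML^7)\ \ge\ \sum_{h<h'<n}gz^{h'}t_N-Mt.
\]
The height of the token is then at most the sum of the active terms on the right, plus $t(I+\tau)$. The inactive term with $h'=n-1$ equals $gM^2L^7t$, which exceeds $t(M+I+\tau)$. So the token survives these steps. Before the last short step, it is on the base line at height $t(I+\tau)$.

\smallskip\noindent\emph{Selecting the transition.}
At this moment the columns of classes $F$ and $D$ have widths $t$ and $td$. Slide the token right to station $j$. By the definition of the numbers $p_i$, it descends by $tP$, to height
\[
t(U+\kappa d_2+\tau).
\]
In a halting configuration, $j=J$ and $U=\kappa=\tau=0$, so the token is at the target. Otherwise the next queue contains the marker, and $U+\tau>0$. Perform the last short step. By~\eqref{eq:mix}, the row now has height $ta-t'ML^6\sim tL^2M$. The token has height $O(tL^2/M)$, so it survives.

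\smallskip\noindent\emph{Changing the state.}
Perform the first five operations of the long step. These do not trim the working row. By~\eqref{eq:mix} and the table in Lemma~\ref{lem:word}, the columns of class $D$ now have width
\[
(t-t')d_2+t'(d+\eta')=td_2+t'(d_1+\eta').
\]
If $\kappa\ne0$, slide the token across the next column. In either case, its height is now
\begin{equation}\label{eq:low}
t(U+\tau)-t'\kappa(d_1+\eta').
\end{equation}

We check that this is positive. We have $\kappa\eta'\le I-L^6$ and $\kappa d_1<L^6$, so it suffices to show that $t(U+\tau)\ge t'I$. If the symbol being read is not the marker, then the marker contributes to $\tau$, and
\[
t\tau\ge t[1]L^{6-N}=t'L^7[1]>t'I.
\]
If it is the marker, then the marker is appended again, and $tU\ge t[1]/L=t'L^N[1]>t'I$.

Perform the last three operations. The row now has height $\sim Mt$, and the token has height $O(t/M)$, so it survives again.

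\smallskip\noindent\emph{Returning.}
The columns of classes $F$ and $D$ now have widths $t'$ and $t'd$. Slide the token leftwards to the base line. This adds $t'(P+\kappa d)$ to~\eqref{eq:low}, giving
\[
t(U+\tau)+t'(P+\kappa d_2-\kappa\eta')=t(U+\tau)+t'q'L^6.
\]
This height is still $O(t/M)$, so the slide stays inside the row. It is exactly the value~\eqref{eq:code} for the next configuration in stage $N+1$.
\end{proof}

\section{Universality}

Given an initial configuration with a queue of length $n$, let $x$ be the point of $G$ on the base line whose height in the working row is given by~\eqref{eq:code} with $N=n+6$. It can be computed in polynomial time. It lies inside the working row at the start of stage $N$, and rows are trimmed from the top, so it survives all the earlier stages without moving. From stage $N$ on we apply Lemma~\ref{lem:step}. By Observation~\ref{obs:trim}, every position of the token lies on the trajectory of $x$ in $G$.

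Two things remain to be shown. The token sometimes slides backwards, so in a halting run we must check that the target is ahead of $x$. In a non-halting run, we must check that the target is not on some part of the trajectory that the token never visits.

\subsection{Halting runs}

\begin{lemma}\label{lem:halt}
If the queue machine halts, the forward trajectory of $x$ in $G$ reaches the target.
\end{lemma}

\begin{proof}
Consider a rightward segment of a trajectory in a trimmed grid, with both ends on vertical grid lines. Define its \emph{length} to be the number of columns crossed by the corresponding segment in $G$. This length is a sum of weights, one for each column that the segment crosses and one for each time that it enters a row. Initially the columns have weight $1$ and the rows have weight $0$. Trimming a row removes one horizontal turn at each entry, so it increases the weight of that row by the total weight of the columns. Likewise, trimming a column increases its weight by the total weight of the rows. Weights never decrease, and the length of a slide is the total weight of the columns that it crosses.

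Let $W_N$ be the total column weight at the end of stage $N$. The only backward slide of that stage has length at most $W_N$. In stage $N+1$, at least two rows are trimmed before class $F$ is. Each column of class $F$ therefore ends stage $N+1$ with weight at least $2W_N$. In particular, $W_{N+1}\ge2W_N$.

Suppose that the token reaches the target in stage $N+1$. Since $J$ is the last station, its final slide crosses every column crossed by the backward slide of stage $N$, if there was one, and at least one more column of class $F$. Any earlier backward slides have total length at most $2W_{N-1}$, which is at most the weight of that extra column. So the final forward slide is at least as long as all the backward slides together.
\end{proof}

\subsection{Non-halting runs}

\begin{lemma}\label{lem:nohalt}
If the queue machine does not halt, the trajectory of $x$ misses the target in both directions.
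\end{lemma}

\begin{proof}
Suppose that it meets the target. Then at every moment a finite segment of a trajectory joins the token to the target in the current grid. The number of times that this segment meets horizontal grid lines never increases: trimming only removes parts of it, and slides stay strictly inside a row.

Just before a column is trimmed, its width exceeds its pitch, so every passage through it meets a horizontal grid line. At such a moment, therefore, the segment makes a bounded number of horizontal turns. Each stage ends by trimming columns and then sliding the token less than one turn. It follows that, at the start of every stage, the segment passes through a number of cells that is bounded independently of $N$.

Follow the segment from the target. In each cell, the coordinate at which it leaves is a linear function of the coordinate at which it enters and the two sizes of the cell. The coefficients depend only on the steepness and on the sides used. Hence the height of the token is given by one of finitely many linear functions of $\vs_N$. Comparing with~\eqref{eq:code}, we obtain
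\begin{equation}\label{eq:finite}
S_N:=\sum_{i=0}^{N-7}[\alpha_i]L^{-i}=\xi_N+L^{-N}\xi_N',
\end{equation}
where the pairs $(\xi_N,\xi_N')$ belong to a finite set.

Number all the symbols that ever enter the queue, in order, so that the initial ones have numbers $n,\dots,2n-1$. Reading symbol $j$ appends symbols $2j$ and $2j+1$. Symbol $n$ is blank, so all symbols with numbers in $[2^in,2^i(n+1))$ are blank, for every $i$. When symbol $j=2^in+2^{i-1}$ is at the front, the queue consists of the symbols in $[j,2j)$. It then has at least $2^{i-1}$ blanks at each end, and it still contains the marker.

Along these stages, the blanks at the back give $S_N\to0$. The blanks at the front, together with the marker, give $L^NS_N\to\infty$. By~\eqref{eq:finite}, the first limit forces $\xi_N=0$ eventually. But then $L^NS_N=\xi_N'$ is bounded, a contradiction.
\end{proof}

Lemmas~\ref{lem:halt} and~\ref{lem:nohalt} together give the following.

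\begin{theorem}\label{thm:flow}
For the fixed grid $G$, the halting problem reduces in polynomial time to deciding whether the forward trajectory of a given rational point passes through a fixed vertex.
\end{theorem}

\subsection{Circle homeomorphisms}

We use two classical results of Denjoy, in their piecewise linear forms~\cite[Chapter VI]{Her}. Let $f$ be an orientation-preserving piecewise linear circle homeomorphism with no periodic point. First, $f$ is topologically conjugate to the rotation by its rotation number, which is irrational. Second, there is a constant $K$ such that all slopes of $f^{(q)}$ lie in $[1/K,K]$ whenever $q$ is the denominator of a continued fraction convergent of the rotation number.

\begin{theorem}\label{thm:main}
There is a universal rational piecewise linear homeomorphism of the circle that is topologically conjugate to an irrational rotation.
\end{theorem}

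\begin{proof}
Let $f$ be the return map of $G$ to the base line. Follow the trajectory forward from the target until it first meets the base line, at a rational point. Take that point as $0$, and scale the base line to length one. By Observation~\ref{obs:return}, $f$ is rational piecewise linear. By Lemmas~\ref{lem:halt} and~\ref{lem:nohalt}, it is universal.

A periodic point would give a closed trajectory. In any grid, a closed trajectory makes a positive number of horizontal turns and a positive number of vertical turns. Trimming keeps it closed, and subtracts one of these two numbers from the other. Since $G$ can be trimmed forever, it has no closed trajectory, and Denjoy's theorem applies.
\end{proof}

\begin{theorem}\label{thm:near}
For every rotation of the circle and every $\varepsilon>0$, there is a universal rational piecewise linear homeomorphism that is uniformly within $\varepsilon$ of the rotation and has all its slopes in $(1-\varepsilon,1+\varepsilon)$.
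\end{theorem}

\begin{proof}
Enlarging a row or column by its pitch is the inverse of trimming it. By Observation~\ref{obs:trim}, any grid obtained from $G$ by finitely many enlargements again has a universal return map with no periodic point. Let $\rho$ be the limiting number of vertical turns per horizontal turn of a trajectory. With the base line oriented downwards, the rotation number is $\rho$ modulo $1$. Enlarging a column adds $1$ to $\rho$, and enlarging a row adds $1$ to $1/\rho$. These operations can prescribe any initial part of the continued fraction of $\rho$. So we may assume that the rotation number of $f$ is within $\varepsilon/2$ of the given angle.

Let $\tilde f$ be a lift of $f$ to the real line, and define
\[
h=\frac1n\sum_{i=0}^{n-1}\tilde f^{(i)}.
\]
This is a lift of a rational piecewise linear homeomorphism, and it satisfies
\[
h(\tilde f(x))=h(x)+\frac{\tilde f^{(n)}(x)-x}{n}.
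\]
Therefore $h\circ\tilde f\circ h^{-1}$ is within $1/n$ of the translation by the rotation number of $\tilde f$. Its slope at $h(x)$, away from breakpoints, is
\[
1+\frac{(\tilde f^{(n)})'(x)-1}{\sum_{i<n}(\tilde f^{(i)})'(x)}.
\]
Take $n$ to be the $j$th smallest denominator of a convergent. The numerator of this fraction has absolute value at most $K$. The earlier convergents alone contribute at least $(j-1)/K$ to its denominator. For large $j$, both required bounds hold.

Finally, conjugate by the rational rotation that takes $h(0)$ to $0$. This preserves both bounds. The combined change of coordinates is a fixed rational piecewise linear map that fixes $0$, so it also preserves universality.
\end{proof}

\section{Conclusions}

We have shown that universal computation needs no more than a fixed, rational, piecewise linear homeomorphism of the circle. The qualitative dynamics of our map is completely understood: every orbit is dense, so every point reaches every open interval. The undecidability lies in recognizing which rational points share an orbit.

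Our map has a very large number of pieces, which we have not tried to reduce. Injective maps with two pieces have decidable reachability~\cite{GKO}, and we do not know where the threshold lies. Our slopes also involve many primes, because of Lemma~\ref{lem:sums}. With dyadic breakpoints and values, and slopes that are powers of two, there is always a periodic point~\cite{GS}, so our construction cannot be carried out. Can a universal map have only slopes of the form $2^i3^j$?

\end{document}
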